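\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{prop}{Proposition}[subsection]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem*{theo*}{Theorem}
\theoremstyle{definition}
\newtheorem{vide}[prop]{}
\newtheorem{defi}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[prop]{Remarks}
\numberwithin{equation}{prop}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Aone}{\mathbb A^1}
\newcommand{\Hit}{\mathbf H}
\newcommand{\m}{\mathfrak m}
\newcommand{\an}{\mathrm{an}}
\newcommand{\spr}{\operatorname{sp}}
\newcommand{\End}{\operatorname{End}}

\begin{document}
\title{On the existence of convergent connections on stable vector bundles in higher dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
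\maketitle

\begin{abstract}
We prove a $p$-adic analogue of the theorem of Donaldson and Uhlenbeck--Yau. On a smooth projective variety, at almost every prime, every stable vector bundle of given rank with vanishing Chern classes underlies a convergent isocrystal after an extension of scalars. We also treat stable systems of Hodge bundles.
\end{abstract}

\tableofcontents

\section*{Introduction}

Let $C$ be a complete algebraically closed extension of $\mathbb Q_p$ and let $X$ be a smooth projective scheme over $\cO_C$. A convergent isocrystal on the special fibre amounts to a vector bundle on $X_C$ with an integrable connection whose Taylor series has radius of convergence $1$. We call such a connection \emph{convergent}. Berthelot conjectured in \cite[4.3]{Be86} that the relative cohomology of a proper smooth morphism is an overconvergent isocrystal. Caro proved a version with coefficients, in terms of arithmetic $\mathcal D$-modules \cite{Ca}. The conjecture itself has now been proved by Qin \cite{Qi}, who reports an independent proof by D'Addezio. These results need no Frobenius structure. They show that isocrystals behave like local systems, but they do not say which vector bundles come from isocrystals.

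Over $\mathbb C$, unitary local systems yield exactly the polystable bundles with vanishing Chern classes. This is due to Narasimhan and Seshadri for curves \cite{NS}, and to Donaldson and Uhlenbeck--Yau in general \cite{Do,UY}. Simpson extended it to variations of Hodge structure and systems of Hodge bundles \cite{Si92}.

Over a $p$-adic field, Faltings showed that semistable bundles of degree $0$ on a Mumford curve come from representations of the Schottky group \cite{Fa83}. Deninger and Werner attached \'etale local systems to bundles with strongly semistable reduction \cite{DW}. On the crystalline side, Esnault and Groechenig proved that a \emph{rigid} connection underlies an $F$-isocrystal for almost all $p$ \cite{EG}.

\bigskip
In this article we prove the following (see \ref{main}).

\begin{theo*}
Let $A$ be a finitely generated domain of characteristic $0$. Let $X$ be a smooth projective $A$-scheme with geometrically connected fibres of dimension $\delta\ge2$, and let $r\ge1$. There is a nonzero $a\in A$ such that, for every $p$, every $C$ as above and every homomorphism $A[1/a]\to\cO_C$, the following holds.
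\begin{enumerate}
\item Every polystable vector bundle of rank $\le r$ on $X_C$ with vanishing Chern classes carries a convergent connection over some complete extension of $C$.
\item Every stable system of Hodge bundles of rank $\le r$ on $X_C$ with vanishing Chern classes is, over some complete extension of $C$, the graded Higgs bundle of a Griffiths transverse filtration on a convergent connection.
\end{enumerate}
\end{theo*}

For a variety over a number field, this excludes finitely many primes. Some exclusion is necessary, even in rank one (\ref{final}). We do not prove that the connection can be chosen over $C$ itself, and we assert neither uniqueness nor a Frobenius structure. The second assertion uses a recent theorem of Hu \cite{Hu}; the first does not.

The proof maximizes the radius of convergence over a family $Y$ of connections on the given bundle. If the maximum is less than $1$, the leading term of the divergence is a nonzero point of the Hitchin base in characteristic $p$. We show that these points sweep out a variety of dimension $\dim Y$, and that the radius can be increased if this variety contains the origin. The model for this step is the finiteness of the $p$-curvature map on opers \cite{Dw,Mo96}.

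In dimension $\ge2$ the Hitchin base can be much larger than $Y$, and the main difficulty is to show that the origin is reached. We prove that the leading terms lie in a \emph{cone} of dimension $\dim Y$. This rests on two facts.
\begin{itemize}
\item In characteristic $0$, a $d$-dimensional component of the moduli space of Higgs bundles has Hitchin image of dimension $d/2$ (\ref{half}).
\item For almost all $p$, the $p$-curvature spectra of the $d$-dimensional components of the moduli space of connections lie in these Hitchin images (\ref{pcurv}). The case $d=0$ is the nilpotence theorem of \cite{EG}. We extend their counting argument by counting with intersection multiplicities.
\end{itemize}

\medskip\noindent
\textbf{Notations.} We keep $A,X,\delta,r$, fix a polarization, and put $S=\operatorname{Spec}A$. To \emph{shrink} $S$ is to invert a nonzero element of $A$. We assume that $S$ is smooth over $\mathbb Z$ and that a prime $\ell$ is invertible on $S$. For a linear map $\psi$ we put $\sigma_i(\psi)=\operatorname{tr}\wedge^i\psi$. We write $\spr$ for the spectral radius of an operator, a tilde for reduction, and $\varpi=|p|^{1/(p-1)}$.

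\medskip\noindent
\textbf{Convention.} Connections and Higgs fields are integrable. Stability means slope stability. Chern classes are taken in geometric $\mathbb Q_\ell$-cohomology.

\section{Reminders and complements on $\lambda$-connections}

We recall the moduli spaces that we need and prove two dimension estimates in characteristic $0$.

\subsection{Moduli spaces}

\begin{vide}[An auxiliary curve]\label{curve}
After shrinking $S$, we fix a smooth complete intersection curve $Z\subset X$ of genus $\ge2$ such that the maps
$$H^0(X,\operatorname{Sym}^i\Omega^1_X)\to H^0(Z,\Omega_Z^{\otimes i})\qquad(1\le i\le r)$$
are split injections of free modules, compatibly with base change. Injectivity is an open condition on $Z$. It holds for a curve of high degree tangent to sufficiently many general tangent vectors.

Let $\Hit$ be the affine space $\bigoplus_{i=1}^rH^0(Z,\Omega_Z^{\otimes i})$, with $\Gm$ acting with weight $i$ on the $i$-th summand. Fix a homogeneous basis $(\omega_j)$, with weights $w_j$. A \emph{cone} is a closed $\Gm$-stable subset of $\Hit$.
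\end{vide}

\begin{vide}[Simpson's results]\label{simpson}
Let $\cM\to S\times\Aone$ be the stack of semistable $\lambda$-connections on vector bundles of rank $r$ with vanishing Chern classes. It is of finite type \cite{La04,La14}. In characteristic $0$ it is a union of connected components of the stack of Gieseker semistable objects \cite{Si92,Si94}. After shrinking, this holds over $S$.

Thus $\cM$ is the quotient of a scheme $Q$ by a general linear group, and it has a quasi-projective GIT quotient $M$ \cite{Si97,La14}. The group $\Gm$ acts by scaling. The fibre $M_1$ parametrizes connections and the fibre $M_0$ parametrizes Higgs bundles. The Hitchin map $h\colon M_0\to\Hit$, $\theta\mapsto(\sigma_i(\theta|_Z))_i$, is proper. We call $h^{-1}(0)$ the nilpotent cone. In characteristic $0$ we have the following.
\begin{enumerate}
\item[(a)] Over $\mathbb C$, the spaces $M_0$ and $M_1$ are homeomorphic to the character variety $M_B$, compatibly with restriction to $Z$. Stable points correspond to irreducible representations \cite{Si92,Si94}. Since $\pi_1(Z)\to\pi_1(X)$ is surjective, restriction defines an injective morphism $M\to M(Z)$ which preserves stability.
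\item[(b)] The morphism $M\to\Aone$ is a product, \'etale locally on $M$ \cite[Theorem 9.1]{Si97}.
\item[(c)] The limit $\lim_{t\to0}t\cdot y$ exists for every $y\in M$, and the quotient by $\Gm$ of the complement of the nilpotent cone is proper \cite[\S\S10--11]{Si97}.
\end{enumerate}
\end{vide}

\begin{vide}[A line bundle]\label{line}
We shrink $S$ so that $M\to M(Z)$ is defined and quasi-finite. Let $\cL$ be the inverse image of the GIT polarization of $M(Z)$. It is ample on proper subvarieties. This polarization is a determinant of cohomology on which scalars act trivially. By Riemann--Roch, for a family $\cE$ parametrized by a complete curve $T$, the degree of $\cL$ on $T$ is therefore a fixed multiple of $\operatorname{ch}_2(\cE|_{Z\times T})$.
\end{vide}

\begin{vide}[Components]\label{comp}
Take the union of the $d$-dimensional irreducible components of the generic fibre of $M_1$, and let $M^d\subset M$ be the reduced closure of its $\Gm$-orbit. By (b) and constructibility, we may shrink $S$ so that $M^d$ is flat over $S\times\Aone$ and its geometric fibre at $(s,\lambda)$ is the reduced union of the $d$-dimensional components of $M_{\lambda,s}$. We put $B_d=h(M^d_0)$. This is a cone.
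\end{vide}

\begin{lemm}[Integral models]\label{model}
After shrinking $S$, the following holds. Let $L$ be an algebraically closed valued field with a map $A\to\cO_L$, and let $(E,\nabla)$ be an irreducible connection of rank $r$ on $X_L$. Then there is a nonzero $u\in\cO_L$ such that $(E,u\nabla)$ extends to an object of $\cM(\cO_L)$ whose closed point is not in the nilpotent cone.
\end{lemm}

\begin{proof}
For the field of Puiseux series over an algebraic closure of $\operatorname{Frac}A$, this follows from (c) and semistable reduction for $Q\to M$. In terms of $Q$, the assertion is a first order sentence about valued fields, with parameters in $A$. The theory of algebraically closed nontrivially valued fields containing the trivially valued field $\operatorname{Frac}A$ is complete \cite{Ro}. By compactness, the sentence holds as soon as finitely many given nonzero elements of $A$ are units in $\cO_L$.
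\end{proof}

\subsection{The image of the Hitchin map}

Here and in the next subsection we work in a geometric fibre of characteristic $0$. The statements are algebraic, so we may take the ground field to be $\mathbb C$.

\begin{vide}\label{hk}
The stable locus of $M_0(Z)$ is a hyperk\"ahler manifold for the $L^2$ metric \cite{Hi}. Its holomorphic symplectic form has weight $1$ under $\Gm$. The image $P$ of the stable locus of $M_0$ is closed, and it is analytic for both the Betti and the Dolbeault complex structures.

The two smooth loci of $P$ agree, since each is the locus where $P$ is a $C^1$ submanifold. Taking successive singular loci, we stratify $P$ by $\Gm$-stable submanifolds with quaternionic tangent spaces (compare \cite{Fu}). On each stratum the symplectic form is nondegenerate, and its inverse has constant norm.
\end{vide}

\begin{prop}\label{half}
Let $M'$ be an irreducible component of $M_0$, of dimension $d$. Then $h(M')$ and $M'\cap h^{-1}(0)$ both have dimension $d/2$.
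\end{prop}

\begin{proof}
1) We show that $\dim h(M')\le d/2$. If the general point of $M'$ is not stable, then $M'$ is the closure of the image of a product of components of smaller ranks under the direct sum map. This map has finite fibres, so we conclude by induction on the rank.

Otherwise, consider the open stratum of $P$ corresponding to $M'$. Let $h_j,h_k$ be two coordinates of $h$. Their Poisson bracket on this stratum is homogeneous of weight $w_j+w_k-1$. The derivative of $\sigma_i(\theta)$ along a harmonic tangent vector has degree $i-1$ in $\theta$. Hence
$$\|dh_j\|\le\text{const}\cdot\sup\nolimits_Z|\theta|^{w_j-1},$$
where $|\theta|$ is computed with the harmonic metric.

By Simpson's estimate, in the form \cite[Proposition 2.1]{Mo16}, $\sup|\theta|$ is bounded by an affine function of the supremum of the eigenvalues of $\theta$. So at the point $(E,t\theta)$ the bracket is $O(|t|^{w_j+w_k-2})$ as $t\to\infty$. Comparing with its weight, we see that it vanishes. The $dh_j$ therefore span an isotropic subspace, and $h$ has rank at most $d/2$.

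2) The space $M_0^d$ is the closure of the set of points of local dimension $d$. By \ref{simpson}(a) it is homeomorphic to an affine variety of dimension $d$, so its cohomology vanishes above degree $d$. A projective subvariety of dimension $b$ gives $c_1(\cL)^b\ne0$. Hence $\dim M'\cap h^{-1}(0)\le d/2$.

Finally, $h(M')$ is a cone and so contains $0$. The theorem on fibre dimensions forces equality in both estimates.
\end{proof}

\subsection{Attracting sets}

A stable system of Hodge bundles defines a stable $\Gm$-fixed point $z\in M_0$. Let $Y_z$ be the set of $y\in M_1$ such that $\lim_{t\to0}t\cdot y=z$. These connections are irreducible, since stability is open. By the Rees construction, each of them has a Griffiths transverse filtration with graded Higgs bundle $z$ \cite{Si97}. If $z=(V,0)$, then $Y_z$ is the set of connections on $V$.

\begin{prop}\label{leafdim}
The set $Y_z$ is an affine variety. It has an irreducible component $Y$ such that $\dim_yM_1\le2\dim Y$ for all $y\in Y$.
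\end{prop}

\begin{proof}
Put $d=\dim_zM_0$, so that $\dim_zM=d+1$. By semicontinuity, $\dim_yM_1\le d$ on $Y_z$. Embed a $\Gm$-stable affine neighbourhood $U\subset M$ of $z$ as a closed subset of a linear representation, with $z=0$. The set $U^+$ of points attracted to $z$ is the intersection of $U$ with the subspace of positive weights. Thus $Y_z=U^+\cap M_1$ is affine.

Let $b=\dim U^+$. Choose $b$ homogeneous functions of positive weight whose only common zero on $U^+$ is $z$. Let $U'$ be their zero locus in $U$.

We claim that the coordinates of positive weight vanish on $U'$ near $z$. If not, take an arc in $U'$ centred at $z$ on which they do not all vanish. Rescale it by $\Gm$ until they are all integral and one is a unit. The other coordinates still tend to $0$. The new centre is then a point of $U'\cap U^+$ other than $z$, which is absurd.

Since $\lambda$ and $h$ have positive weights, $U'$ lies in the nilpotent cone near $z$. By \ref{half} we get $d+1-b\le d/2$, that is, $b\ge d/2+1$.

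On the other hand, the attracting set of $z|_Z$ in $M_0(Z)$ is isotropic. Indeed it is an affine space with positive weights, and so carries no nonzero $2$-form of weight $1$. By the stratification of \ref{hk}, $\dim U^+\cap M_0\le d/2$. A $b$-dimensional component of $U^+$ is therefore not contained in $M_0$. Its fibre at $\lambda=1$ has dimension at least $d/2$.
\end{proof}

\begin{prop}\label{closed}
The set $Y_z$ is closed in $M_1$.
\end{prop}

\begin{proof}
By \ref{simpson}(a) and (c), $Y_z$ is the inverse image of the corresponding subset of $M_1(Z)$. On a curve of genus $\ge2$, the set of connections attracted to a stable fixed point is closed. This was conjectured by Simpson, and proved in \cite{DS} in rank $2$ and in \cite{Hu} in general.

We give a direct proof for $z=(V,0)$. Like that of \cite{Hu}, it uses the determinant of cohomology. Let $\mathcal V$ be a vector bundle with relative connection on $X_{\mathbb C[[t]]}$ whose generic fibre is the constant bundle $V$. We must show that $\mathcal V_0\simeq V$.

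Glue $\mathcal V|_Z$ with the constant bundle to obtain a bundle $\cW$ on $Z\times\mathbb P^1$. Let $f$ be the projection to $\mathbb P^1$, and let $a_Z$, $a_{\mathbb P}$ be the two components of the Atiyah class. Relative connections exist away from $0$ and formally at $0$. So $a_Z$ comes from $H^1(\mathbb P^1,f_*(\End\cW\otimes\Omega_Z))$. Since the family is generically constant, the image of $a_{\mathbb P}$ in $R^1f_*\End\cW\otimes\Omega_{\mathbb P^1}$ is a torsion section. The trace pairing
$$f_*(\End\cW\otimes\Omega_Z)\otimes R^1f_*\End\cW\to\cO_{\mathbb P^1}$$
kills torsion. Hence $\operatorname{ch}_2(\cW)=\pm\operatorname{tr}(a_Z\cup a_{\mathbb P})=0$.

As $V|_Z$ is stable of degree $0$, there is a nonzero bundle $G$ on $Z$ with $H^*(Z,V\otimes G)=0$ \cite[I.2]{Fa93}, and $\chi(G)=0$. By Riemann--Roch, the torsion sheaf $R^1f_*(\cW\otimes G)$ has length $-\operatorname{rk}(G)\operatorname{ch}_2(\cW)=0$. So $\cW_0\otimes G$ is acyclic and $\cW_0$ is semistable.

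By openness, $\mathcal V_0$ is semistable on a general complete intersection curve, hence on $X$. Semicontinuity gives a nonzero map $V\to\mathcal V_0$. It is an isomorphism because $V$ is stable and both bundles have the same rank and slope.
\end{proof}

\section{On the $p$-curvature of a component of the moduli space}

Let $s\in S(k)$ with $k$ algebraically closed of characteristic $p$. Let $s'$ be its Frobenius twist, so that $X_{s'}=X_s^{(p)}$. The characteristic polynomial of the $p$-curvature, restricted to $Z$, defines a morphism $\chi\colon M_s\to\Hit_{s'}$. It exists over any base of characteristic $p$ and is homogeneous with weights $pw_j$. On $M_{0,s}$ its coordinates are the $h_j^p$. The morphism $(\chi,\lambda)$ is proper, by \cite{La21} and \ref{curve}. The aim of this section is to prove that $\chi(M^d_s)\subset B_{d,s'}$.

\subsection{Infinitesimal neighbourhoods of the nilpotent cone}

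\begin{lemm}[Base change]\label{bc}
Let $T$ be of finite type over $S$ and let $T'\subset M\times_ST$ be a closed subscheme. After shrinking $S$, each geometric fibre of $T'\to T$ is the GIT quotient of its inverse image in $Q$.
\end{lemm}

\begin{proof}
By noetherian induction we may suppose that $T$ is affine, integral, regular and dominant over $S$, and we may shrink $T$. Work over an affine open subset of $M$, and let $R$ be the ring of the inverse image of $T'$. We may suppose $R$ flat over $T$.

The cohomology algebra $H^*(GL,R)$ is finitely generated \cite{vdK}. After tensoring with $\mathbb Q$, it is the ring of $T'$, placed in degree $0$. The same is therefore true after inverting one integer. The Hochschild complex is then a resolution of this ring by flat modules. As $T$ is regular, it remains one after any base change.
\end{proof}

\begin{lemm}[Cartier transform]\label{cartier}
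Fix $N\ge2$. After shrinking $S$, for every $s$ as above there is a closed immersion $c$ of the nilpotent cone of $M_{0,s'}$ into $M_{1,s}$ such that:
\begin{enumerate}
\item $c^*\cL$ is numerically equivalent to $\cL^{\otimes p}$;
\item for each closed point $z$ of the nilpotent cone there is an isomorphism $\cO_{M_{1,s},c(z)}/\m^N\simeq\cO_{M_{0,s'},z}/\m^N$, compatible with $c$, which carries $\chi$ to $h$.
\end{enumerate}
\end{lemm}

\begin{proof}
Since $S$ is smooth, $X_{s'}$ lifts to $W_2(k)$. By \cite[Theorem 2.8]{OV}, there is an exact $k$-linear equivalence between Higgs modules on $X_{s'}$ and modules with connection on $X_s$, both nilpotent of level $<p$. Locally the underlying module is the Frobenius inverse image. With a suitable sign convention, the $p$-curvature is the inverse image of the Higgs field. By functoriality the equivalence applies to families.

Filtering a nilpotent Higgs module shows that the equivalence acts on classes in $K$-theory by Frobenius inverse image. It therefore preserves semistability and the vanishing of Chern classes.

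Suppose that the coordinates of $h$, or of $\chi$, lie in an ideal of the parameter ring whose $N$-th power is zero. By Cayley--Hamilton and \ref{curve}, the level is then at most $\delta rN$. We may assume $p>\delta rN$. So the inverse images of the $N$-th neighbourhood of $0$ in $\cM_{0,s'}$ and in $\cM_{1,s}$ are isomorphic stacks.

Apply \ref{bc} to the nilpotent cone and to the $N$-th neighbourhoods of the points of $M$. The universal property of the quotients gives $c$, and gives mutually inverse maps as in 2. The morphism $c$ is proper, injective and unramified, hence a closed immersion.

A complete curve in the nilpotent cone has a finite cover $T$ carrying a family. The transform multiplies $\operatorname{ch}_2$ on $Z\times T$ by the degree $p$ of the Frobenius of $Z$. By \ref{line} this gives 1.
\end{proof}

For the local ring $R$ of a $k$-scheme of finite type at a closed point, let $R^d$ denote the local ring of the reduced union of the $d$-dimensional components.

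\begin{lemm}[Multiplicities]\label{mult}
For every $b$ there is an $N$ with the following property. Let $R_1,R_2$ be local rings of closed points of geometric fibres of $M\to S\times\Aone$ over the same field $k$. Let $I_1,I_2$ be proper ideals which correspond under a $k$-isomorphism $R_1/\m^N\simeq R_2/\m^N$. Suppose that $R_1^d\ne0$ and $\m^bR_1^d\subset I_1R_1^d$. Then the same holds for $R_2,I_2$, and the Samuel multiplicities $e(I_1;R_1^d)$ and $e(I_2;R_2^d)$ are equal.
\end{lemm}

\begin{proof}
By Nakayama's lemma we may replace $I_i$ by $I_i+\m^{b+1}$. The pairs $(R_i,I_i)$ then belong to a family of finite type. Suppose that there is a counterexample for each $N$, and pass to a nonprincipal ultraproduct of the ground fields. We obtain two pairs in the same family, with an isomorphism $\widehat R_1\simeq\widehat R_2$ respecting the ideals.

By excellence, the completion of $R_i^d$ is the quotient of $\widehat R_i$ by the intersection of its minimal primes of dimension $d$. So the conclusion holds for these two pairs. The formation of reduced components commutes with ultraproducts \cite{vdDS}, and multiplicity is a constructible function in a family. Hence the conclusion holds for almost all the counterexamples, a contradiction.
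\end{proof}

\subsection{Comparison with the Hitchin image}

\begin{theo}\label{pcurv}
After shrinking $S$, we have $\chi(M^d_s)\subset B_{d,s'}$ for every $d$ and every geometric point $s$ of positive characteristic.
\end{theo}

\begin{proof}
Fix $d$ with $M^d$ nonempty and put $e=d/2$. By \ref{half} we may assume that the fibres of $B_d$ and of $M^d_0\cap h^{-1}(0)$ have dimension $e$. By flatness and homogeneity it suffices to treat $\lambda=1$. Suppose that $y\in M^d_{1,s}$ and $\chi(y)\notin B_{d,s'}$.

Fix once and for all a weight $w$ such that the forms of weight $w$ embed the weighted projective space of $\Hit$. There are forms $f_1,\dots,f_e$ of weight $w$ which vanish at $\chi(y)$ and whose only common zero on $B_{d,s'}$ is $0$. Consider the $e$-cycle
$$\Xi'=[M^d_{0,s'}]\cdot\operatorname{div}(f_1\circ h)\cdots\operatorname{div}(f_e\circ h).$$
It is supported on the nilpotent cone. All degrees below are taken with respect to $\cL$.

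$\bullet$ Step 1: \emph{conservation of number.} Let $W\subset M^d_s$ be the zero locus of the $f_i\circ\chi$. Its image under $(\chi,\lambda)$ is closed, is stable under an action with positive weights, and meets $\lambda=0$ only at the origin. This image is thus finite over $\Aone$, and $W\to\Aone$ is proper.

The fibre $W_0$ has dimension $e$. By semicontinuity, homogeneity and Krull's theorem, every fibre has pure dimension $e$. The effective cycles
$$\Xi_\lambda=[M^d_{\lambda,s}]\cdot\operatorname{div}(f_1\circ\chi)\cdots\operatorname{div}(f_e\circ\chi)$$
have support $W_\lambda$, and their degree is independent of $\lambda$ \cite[Chapters 2 and 10]{Ful}. On $M_{0,s}$, each $f_i\circ\chi$ is the $p$-th power of a function whose Frobenius twist is $f_i\circ h$. Therefore
\begin{equation}\label{total}
\deg\Xi_1=\deg\Xi_0=p^e\deg\Xi'.
\end{equation}

$\bullet$ Step 2: \emph{we have $\Xi_1\ge c_*\Xi'$.} Let $\Gamma$ be a component of $\Xi'$, of multiplicity $\mu$. Choose a smooth closed point $z\in\Gamma$ lying on no other component of $\Xi'$, and such that $c(z)$ lies on no component of $\Xi_1$ different from $c(\Gamma)$. In one of finitely many fixed affine charts, choose affine linear functions $v_1,\dots,v_e$ forming regular parameters of $\Gamma$ at $z$.

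By the associativity formula, $\mu$ is the multiplicity of the ideal $(f_i\circ h,v_i)$ in $\cO_{M^d_{0,s'},z}$. These ideals belong to a family of finite type, so they contain $\m^b$ for some $b$ independent of all choices. Take $N\ge2$ as in \ref{mult}, and suppose $S$ shrunk as in \ref{cartier}.

Transport the $v_i$ by \ref{cartier} and lift them to functions $v_i'$ at $c(z)$. They are regular parameters of $c(\Gamma)$. By \ref{mult}, the point $c(z)$ lies on $M^d_{1,s}$, and the ideal $(f_i\circ\chi,v_i')$ has multiplicity $\mu$ there. Hence $c(z)\in W_1$, and $c(\Gamma)$ is a component of $\Xi_1$ of multiplicity $\mu$.

$\bullet$ Step 3: \emph{conclusion.} By \ref{cartier}, $\deg c_*\Xi'=p^e\deg\Xi'$. Since $\cL$ is ample on $W_1$, Step 2 and \eqref{total} give $\Xi_1=c_*\Xi'$. So $\chi$ vanishes on $W_1$. But $y\in W_1$ and $\chi(y)\ne0$.
\end{proof}

\begin{vide}[The final choice of $S$]\label{choice}
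Fix homogeneous equations over $A$ for the cones $B_d$. We shrink $S$ so that \ref{model} and \ref{pcurv} hold, and so that for each residue characteristic $p$, the number $p-1$ exceeds $r$ and the weights of these equations. The scheme $M^d\otimes\mathbb F_p$ is reduced by \ref{comp}. So the Frobenius twists of the equations of $B_d$, composed with $\chi$, vanish on it as functions.
\end{vide}

\section{The obstruction to convergence}

In this section $C$ is a complete algebraically closed extension of $\mathbb Q_p$ with $|C^\times|=\mathbb R_{>0}$, and $A\to\cO_C$ is given. The letter $L$ denotes a complete extension of $C$.

\subsection{Adapted norms}

The invariant defined below is a form of the refined radius of convergence of \cite{Xi}. We need a description of it which is stable under perturbation.

\begin{lemm}\label{perturb}
Let $\psi$ be a linear endomorphism of an $r$-dimensional ultrametric normed space, and let $T$ be an additive endomorphism. Suppose that $\|\psi\|\le G$ and $\|T-\psi\|\le\varepsilon$, where $0<\tau\le1\le G$ and $\varepsilon G^{r-1}<\tau^r$. Then
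$$\max(\tau,\spr T)=\max\bigl(\tau,\max\nolimits_i|\sigma_i(\psi)|^{1/i}\bigr).$$
\end{lemm}

\begin{proof}
Let $\mu$ be the right hand side, which equals $\max(\tau,\spr\psi)$. Put $\|v\|'=\max_{0\le j<r}\mu^{-j}\|\psi^jv\|$. Cayley--Hamilton gives $\|\psi\|'\le\mu$. Moreover $\|T-\psi\|'\le\varepsilon(G/\tau)^{r-1}<\tau$. Hence $\spr T\le\mu$ and $\|T^j-\psi^j\|'<\mu^j$ for all $j\ge1$. If $\spr\psi=\mu$, then $\|\psi^j\|'=\mu^j$, and so $\|T^j\|'=\mu^j$.
\end{proof}

Fix a rational function $t$ on $Z_C$ which is a unit and an \'etale coordinate at the generic point of the special fibre. Let $F$ be the completion of $L(Z)$ for the Gauss norm. The operators $\partial_t^j/j!$ have norm $\le1$ on $F$. Let $(W,\nabla)$ be a differential module of rank $r$ over $(F,\partial_t)$, and put $\nabla^{[j]}=\nabla^j/j!$. Its generic radius of convergence is $R(W)=\varpi/\spr\nabla\le1$ \cite[Chapter 9]{Ke}.

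Fix $\tau<1<G$ with $G^r|p|/\varpi<\tau^r$, and put $\varepsilon=G|p|/\varpi$.

\begin{defi}\label{adapted}
Let $0<\rho<1$. Let $m\ge0$ be the least integer with $\rho^{p^m}\le|p|^{1/p}$, and put $q=p^m$ and $n=pq$. Choose $\gamma\in C$ with $|\gamma|=\varpi\rho^{-n}$ and put $T=\gamma^{-1}\nabla^{[n]}$. Since $|n!|=\varpi^{n-1}$, we have $\spr T=(\rho/R(W))^n$.

An $F$-norm on $W$ is \emph{$\rho$-adapted} if
$$\|T\|<G\qquad\text{and}\qquad\|\nabla^{[j]}\|<\varepsilon|\gamma|\quad(0\le j<n).$$
A basis is $\rho$-adapted if its supremum norm is. By Leibniz's rule, this means that the matrices of $T$ and of the $\nabla^{[j]}$ satisfy the same inequalities. Any norm can be approximated by supremum norms, so an adapted norm yields an adapted basis.
\end{defi}

\begin{lemm}\label{invariant}
Given a $\rho$-adapted norm, there is an $F$-linear $\psi$ with $\|T-\psi\|<\varepsilon$. For an adapted basis one may take the matrix of $T$. Moreover:
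\begin{enumerate}
\item $\max\bigl(\tau,(\rho/R(W))^n\bigr)=\max\bigl(\tau,\max_i|\sigma_i(\psi)|^{1/i}\bigr)$;
\item if $R(W)\ge\rho$, the reductions $\widetilde\sigma_i(W)$ of the $\sigma_i(\psi)$ depend neither on $\psi$ nor on the adapted norm.
\end{enumerate}
\end{lemm}

\begin{proof}
Let $\psi$ agree with $T$ on a nearly orthogonal basis. By Leibniz's rule, $T-\psi$ involves only the $\gamma^{-1}\nabla^{[j]}$ with $j<n$, so it has norm $<\varepsilon$. Assertion 1 follows from \ref{perturb}.

For a fixed norm, two choices of $\psi$ change $\sigma_i$ by at most $\varepsilon G^{r-1}<1$. Given two adapted norms, the norms $\max(\|\cdot\|_1,b\|\cdot\|_2)$ are adapted for all $b>0$. A map $\psi$ which suits one value of $b$ also suits the nearby values. So the reductions are independent of $b$. For small and for large $b$ we recover the two given norms, up to a scalar.
\end{proof}

\subsection{Frobenius antecedents}

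From now on in this section $L$ is algebraically closed, with residue field $\kappa$. For a connection $E$ on $X_L$, put $R(E)=\min_i\varpi/\spr\nabla_i$. Here the $\nabla_i$ are the derivations attached to \'etale coordinates, acting at the Gauss point of $X_L$.

By the maximum principle, $R(E)$ is the radius of the largest open tube of the diagonal on which the Taylor isomorphism converges. Thus $E$ is convergent if and only if $R(E)=1$ (see \cite{LS}), and $R(E|_Z)\ge R(E)$. The radius of an extension is the smaller of the two radii.

Since $S$ is smooth, the Frobenius twist of $A\to\cO_L/p$ lifts to a map $A\to\cO_L$. Let $X'\supset Z'$ be the corresponding fibres. The next lemma is the global form of the antecedent of Christol and Dwork (\cite{CD}, \cite[10.4]{Ke}; compare \cite{Be00}).

\begin{lemm}\label{antecedent}
Frobenius induces an exact $L$-linear equivalence $\Phi$ from connections on $X'_L$ of radius $>|p|$ to connections on $X_L$ of radius $>|p|^{1/p}$. It commutes with restriction to the curve, and $R(\Phi E')^p=R(E')$. If $E'$ is irreducible of rank $r$, the moduli spaces have the same local dimension at $E'$ and at $\Phi E'$.
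\end{lemm}

\begin{proof}
Two local liftings of the relative Frobenius agree modulo $p$. When $R(E')>|p|$, the Taylor isomorphism identifies the two inverse images. This defines $\Phi$, compatibly with restriction.

Choose invertible local coordinates and the lifting $t_i'\mapsto t_i^p$. On generic fibres it is a $\mu_p^\delta$-torsor, and the group moves points by at most $\varpi$. If $R(E)>\varpi$, the Taylor isomorphism is therefore a descent datum on $E$, and every horizontal map respects it. For $\rho>\varpi$, the quotient by $\mu_p^\delta$ of a generic open polydisc of radius $\rho$ is a polydisc of radius $\rho^p$. This gives the local equivalence and the formula for the radii. The local antecedents glue by full faithfulness, and the result is algebraic by GAGA.

Deformations over Artinian $L$-algebras are iterated self-extensions, so $\Phi$ identifies the deformation functors. At an irreducible connection, this functor is pro-represented by the completed local ring of $M_1$.
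\end{proof}

\subsection{The obstruction lies in the Hitchin image}

Let $E$ be an irreducible connection of rank $r$ on the fibre at any point of $S(\cO_L)$. Choose $u$ and an integral model $\cE$ of $(E,u\nabla)$ as in \ref{model}. Let $b_j\in\cO_L$ lift the coordinates of $\chi(\cE/p\cE)$, and put $\nu=\max_j|b_j|^{1/w_j}$.

\begin{lemm}\label{size}
If $|u|<1$, then $\nu=1$ and $R(E)=|u|\varpi$. If $R(E)\le|p|^{1/p}$, then
$$\nu=\bigl(|u|\varpi/R(E)\bigr)^p\ge\varpi.$$
\end{lemm}

\begin{proof}
Choose $\tau_1$ with $|p|^{1/r}<\tau_1<\varpi$. For a coordinate derivation on $X$ or on $Z$, the operator $(u\nabla_i)^p$ preserves the lattice $\cE$ at the Gauss point. Modulo $p$ it is the $p$-curvature, so it is within $|p|$ of a linear map. Lemma \ref{perturb} with $G=1$, together with the split injections of \ref{curve}, gives
$$\bigl(|u|\varpi/R(E)\bigr)^p\le\max(\tau_1,\nu)=\max\Bigl(\tau_1,\bigl(|u|\varpi/R(E|_Z)\bigr)^p\Bigr).$$
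Since $R(E|_Z)\ge R(E)$, we obtain $\max(\tau_1,(|u|\varpi/R(E))^p)=\max(\tau_1,\nu)$.

If $|u|<1$, the closed fibre is a Higgs bundle which is not nilpotent, so $\nu=1$. If $|u|=1$ and $R(E)\le|p|^{1/p}$, then $(\varpi/R(E))^p\ge\varpi^p/|p|=\varpi$. Both assertions follow.
\end{proof}

\begin{prop}\label{cone}
Let $E$ be an irreducible connection of rank $r$ on $X_L$ with $R(E)=\rho<1$, and let $d=\dim_EM_{1,L}$. Let $W$ be the differential module of $E|_Z$ over $F$. Then $W$ has a $\rho$-adapted norm, and $R(W)=\rho$. Moreover there is a nonzero point $(\eta_j)\in B_d(\kappa)$ such that
\begin{equation}\label{eta}
\widetilde\sigma_i(W)=\Bigl(\sum_{w_j=i}\eta_j\,\widetilde\omega_j/(d\tilde t\,)^i\Bigr)^n\qquad(1\le i\le r).
\end{equation}
\end{prop}

\begin{proof}
Keep $m,q,n,\gamma$ from \ref{adapted}. By \ref{antecedent} we can write $E=\Phi^mE'$. Here $E'$ is irreducible, $R(E')=\rho^q\le|p|^{1/p}$, and the local dimension at $E'$ is $d$. Let $u,\cE,b_j,\nu$ be attached to $E'$, and put $\Lambda=|u|^{-1}$. By \ref{size},
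$$\nu\ge\varpi,\qquad|\gamma|=\nu\Lambda^p/|p|.$$
If $m\ge1$, then $\rho^q>|p|$, so \ref{size} also gives $\Lambda<|p|^{-1}$.

1) \emph{A point of the cone.} The $\cO_L$-point of $M$ defined by $\cE$ lies in $M^d$, because its generic point does. Let $f$ be one of the twisted equations of $B_d$, of weight $w<p-1$. By \ref{choice}, $|f(b)|\le|p|<\nu^w$. Hence, for any $\beta$ with $|\beta|=\nu$, the reductions of the $b_j/\beta^{w_j}$ form a nonzero point of the $(m+1)$-st Frobenius twist of $B_d$. As $\kappa$ is perfect, they can be written $\eta_j^n$ with $(\eta_j)\in B_d(\kappa)$.

2) \emph{A norm on the antecedent.} On the curve, use the lifting $t'\mapsto t^q$ of the iterated Frobenius. Then $W=F\otimes_{F'}W'$, where $(W',\nabla')$ is the differential module of $E'$. For the norm defined by $\cE$, choose a linear $\psi$ within $|p|$ of $\Psi=(u\nabla')^p$. Replace this norm by $\max_{0\le j<r}\nu^{-j}\|\psi^jv\|$.

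The map $\psi$ commutes with $u\nabla'$ modulo $p$, and $|p|<\nu^r$. So the new norm satisfies
$$\|u\nabla'\|\le1,\qquad\|\psi\|\le\nu,\qquad\|\Psi-\psi\|<\nu.$$
Give $W$ the norm obtained by extension of scalars.

3) \emph{This norm is adapted.} Put $\Theta=t'\nabla'$, so that $\|\Theta\|\le\Lambda$. On $W'$ we have $t^j\nabla^{[j]}=\binom{q\Theta}{j}$. If $q\nmid l$, then $\|q\Theta/l\|<1$. Separating the factors according to whether their index is divisible by $q$, we get
$$\binom{q\Theta}{qi}=\pm\binom{\Theta}{i}\prod_{0<l<qi,\ q\nmid l}\Bigl(1-\frac{q\Theta}{l}\Bigr).$$
For $qi<j<q(i+1)$, the operator $\binom{q\Theta}{j}$ is $\binom{q\Theta}{qi}$ times an operator of norm at most $|q/j|\Lambda<1$. With Leibniz's rule, we deduce that on $W$
$$\|\nabla^{[j]}\|\le\Lambda^{p-1}\le(|p|/\varpi)\,|\gamma|\qquad(0\le j<n).$$

Now take $i=p$, and use $\binom{\Theta}{p}=t'^p\nabla'^p/p!$. Put $\beta=\pm u^p\,p!\,\gamma$, so that $|\beta|=\nu$. On $W'$, the operator $T$ is $\beta^{-1}\Psi$ composed with an operator at distance $<1$ from the identity. By Leibniz's rule again, $\|T-\beta^{-1}\psi\|<1$ on $W$. Since $\|\beta^{-1}\psi\|\le1$, the norm is adapted.

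A linear map within $\varepsilon$ of $T$ is at distance $<1$ from $\beta^{-1}\psi$. So its $\sigma_i$ are integral and have the same reductions as the $\sigma_i(\beta^{-1}\psi)$. By the definition of $\chi$, these reductions are given by \eqref{eta}. They are not all zero, so $R(W)=\rho$ by \ref{invariant}.
\end{proof}

In particular $R(E)=R(E|_Z)$ for every irreducible $E$ of rank $r$.

\section{Existence of convergent connections}

We now maximize the radius over a half-dimensional affine family.

\subsection{Half-dimensional affine families}

\begin{theo}\label{family}
Let $S$ be as in \ref{choice}. Let $C$ be a complete algebraically closed extension of $\mathbb Q_p$ with a map $A\to\cO_C$. Let $Y\subset M_{1,C}$ be a closed irreducible affine subvariety consisting of irreducible connections. Suppose that $\dim_yM_{1,C}\le2\dim Y$ for all $y\in Y$. Then $Y$ contains a convergent connection over some complete extension of $C$.
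\end{theo}

\begin{proof}
Enlarging $C$, we assume that it is spherically complete, with $|C^\times|=\mathbb R_{>0}$. Let $k$ be its residue field and put $e=\dim Y$. The radius defines a function $R$ on the Berkovich space $Y^\an$. Suppose that $R<1$ everywhere.

$\bullet$ Step 1: \emph{local description of $R$.} Choose an \'etale surjection $U\to Y$, with $U$ affine, over which there is a family of connections. Every $P\in\cO(U)\otimes_CC(Z)$ can be written $\sum a_l\otimes\varphi_l$ with the $\varphi_l$ orthonormal for the Gauss norm. Its Gauss norm above $y\in U^\an$ is then the continuous function $\|P\|_y=\max_l|a_l(y)|$.

Let $y_0\in U^\an$ and $\rho=R(y_0)$. By \ref{cone} there is a $\rho$-adapted norm over the completed algebraic closure of $\mathcal H(y_0)$. Its restriction to the differential module over $\mathcal H(y_0)$ is adapted. By density, we find an adapted basis in which the matrices of the $\nabla^{[j]}$ have entries in $(\cO(U)\otimes C(Z))[1/\Delta]$, for some $\Delta$ with $\|\Delta\|_{y_0}\ne0$.

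This basis remains $\rho$-adapted on a neighbourhood of $y_0$ defined by finitely many strict inequalities between such Gauss norms. Write the $\sigma_i$ of the matrix of $T$ as $P_i/P_0$, with $P_0$ a power of $\Delta$. By \ref{invariant}, $R$ is continuous at $y_0$, and on this neighbourhood
\begin{equation}\label{local}
R(y)\ge\rho\iff\forall i\ \|P_i\|_y\le\|P_0\|_y,\qquad
R(y)>\rho\iff\forall i\ \|P_i\|_y<\|P_0\|_y .
\end{equation}

$\bullet$ Step 2: \emph{the maximum is attained.} If $R(y)\ge\rho$, then $|u|\ge\rho$ by \ref{size}. The points of $M_C^\an$ which extend to integral points and satisfy $|\lambda|\ge\rho$ form a compact set. Its image under $z\mapsto\lambda(z)^{-1}\cdot z$ contains $\{R\ge\rho\}$. Since $Y$ is closed, $\{R\ge\rho\}$ is compact.

Thus $R$ has a maximum, which we now denote by $\rho<1$. Put $D=\{R=\rho\}\subset Y^\an$.

$\bullet$ Step 3: \emph{a peak point.} By \eqref{local}, compactness, and the openness of \'etale maps, $D$ is the image of finitely many affinoid domains of $U^\an$. Their Shilov points have residue fields of transcendence degree $e$ over $k$. Among these points, choose a minimal set $\Sigma$ such that $\sup_D|f|=\max_\Sigma|f|$ for all $f\in\cO(Y)$. Fix $y\in\Sigma$.

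By minimality there is $g\in\cO(Y)$ with $|g(y)|=1$ and $|g|<1$ on $\Sigma\setminus\{y\}$. If $|f(y)|=1$, then $g^Nf$ is bounded by $1$ on $D$ for large $N$. It follows that the ring
$$\mathcal A=\{\widetilde{f(y)}\;:\;f\in\cO(Y),\ \sup\nolimits_D|f|\le1\}$$
has transcendence degree $e$ over $k$.

$\bullet$ Step 4: \emph{specialization.} Let $L$ be the completed algebraic closure of $\mathcal H(y)$, with residue field $\kappa$. Proposition \ref{cone} gives $\eta=(\eta_j)\in B_d(\kappa)$ for some $d\le2e$. Use the description \eqref{local} near $y$.

Let $v$ be a valuation of $\kappa$ which is trivial on $k$. Composing it with the valuation of $L$ makes $L$ a valued extension of $C$, possibly of higher rank. Strict inequalities at $y$ remain true for the composite valuation. By \eqref{eta}, if $v(\eta_j)\ge0$ for all $j$, then $\|P_i\|\le\|P_0\|$ for the composite valuation. If $v(\eta_j)>0$ for all $j$, these inequalities are strict.

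The theory of algebraically closed valued fields is model complete \cite{Ro}. So any finite system of inequalities between elements of $\cO(U)$ which holds for the composite valuation also holds at some point of $U(C)$. We use this twice.

a) Suppose that $v\ge0$ on $k[\eta]$ and that $v(\widetilde{f(y)})<0$ for some $f$ bounded by $1$ on $D$. We obtain a $C$-point with $R\ge\rho$ and $|f|>1$, which is impossible. Hence $\mathcal A$ is integral over $k[\eta]$, and $k[\eta]$ has transcendence degree at least $e$.

b) We have $\dim B_{d,k}=d/2\le e$. By a), $\eta$ therefore lies over the generic point of an irreducible component of $B_{d,k}$. This component is a cone, so it contains the origin. There is thus a valuation $v$ with $v(\eta_j)>0$ for all $j$. We obtain a $C$-point with $R>\rho$. This contradicts the choice of $\rho$.
\end{proof}

\subsection{Stable bundles and systems of Hodge bundles}

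\begin{theo}\label{main}
Shrink $S$ so that \ref{choice} holds in every rank $\le r$. Let $C$ be a complete algebraically closed extension of $\mathbb Q_p$ with a map $A\to\cO_C$.
\begin{enumerate}
\item Let $V$ be a polystable vector bundle of rank $\le r$ on $X_C$ with vanishing Chern classes. Then $V_L$ carries a convergent connection for some complete extension $L$ of $C$.
\item Let $z$ be a stable system of Hodge bundles of rank $\le r$ on $X_C$ with vanishing Chern classes. Then, for some complete extension $L$ of $C$, there is a convergent connection on $X_L$ with a Griffiths transverse filtration whose graded Higgs bundle is $z_L$.
\end{enumerate}
\end{theo}

\begin{proof}
By \ref{leafdim} and \ref{closed}, some component of $Y_z$ satisfies the hypotheses of \ref{family}. This proves 2. The stable summands of $V$ have vanishing Chern classes \cite[Theorem 2]{Si92}. Assertion 1 follows by applying the case of a zero Higgs field to each summand in turn and taking the direct sum.
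\end{proof}

\begin{rema}\label{final}
$\bullet$ When $Y$ is a point, Theorem \ref{family} says that rigid connections are convergent for almost all $p$. This case goes back to \cite{EG}.

$\bullet$ Good reduction alone does not suffice, for any $p$. The construction of Godeaux, Serre and Raynaud \cite{Ra} gives a smooth projective scheme $X$ over $W(\overline{\mathbb F}_p)$, of relative dimension $\ge2$, with a $\mu_p$-torsor $\widetilde X\to X$ whose total space is a complete intersection. The generic fibre of $X$ has no nonzero global $1$-form. So the associated line bundle of order $p$ has a single connection.

If the torsor is locally $x^p=g$, this connection is $d\pm dg/(pg)$. The torsor is nontrivial on the special fibre, since a complete intersection has only constant functions. Hence $d\tilde g\ne0$, and the radius is $|p|\varpi<1$.
\end{rema}

\end{document}
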